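\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator\Sk{\mathsf{Sk}}
\DeclareMathOperator\Bis{Bis}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Pic{Pic}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}

\title{On finite distance singularities for toric degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Mirror symmetry predicts that a family of simply connected Calabi--Yau threefolds with a large complex structure limit and a Lagrangian section also has a singular member at finite Weil--Petersson distance. We prove this when the section is a component of the real locus: the fibers then degenerate to a singular Calabi--Yau threefold with canonical singularities. The result applies to all simple toric degenerations of simply connected threefolds with positive real gluing data, and to the Gross--Siebert mirror of a simple toric degeneration of simply connected threefolds with arbitrary gluing data. The proof uses neither equations nor Picard--Fuchs operators. It rests on an inequality of Bogomolov type, valid on every real Calabi--Yau threefold, between the Hodge components of the real locus and the distance to the boundary of the moduli space.
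\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The mirror quintic family has two singular fibers~\cite{COGP}. One is the large complex structure limit. The other is the \textit{conifold point}, which lies at finite Weil--Petersson distance and at which a $3$-sphere collapses. Kontsevich's homological mirror symmetry conjecture~\cite{Kon} accounts for both. The first monodromy should correspond to tensoring with an ample line bundle. The second should correspond to the spherical twist in the structure sheaf~\cite{ST}, whose mirror is a Lagrangian section of the Strominger--Yau--Zaslow fibration.

The general mirror constructions now available see only the first of these points. The reconstruction algorithm of Gross and Siebert~\cite{GSreal} produces a family over a formal disk, which Ruddat and Siebert realize over a small analytic disk~\cite{RS}. Bai and Haney~\cite{BH}, following a proposal of Perutz and Siebert, build a mirror functor from a maximally unipotent degeneration under two hypotheses. One is the commutativity of a Floer cohomology ring, since proved by Krutowski~\cite{Kru}. The other is the existence of a tropical Lagrangian section, which for suitable real toric degenerations they find in the \textit{positive real locus}. Groman~\cite{Gro} reconstructs a non-Archimedean mirror from relative symplectic cohomology, and van Garrel and Siebert~\cite{vGS} study periods over the positive real locus in a local example. All of this work takes place near the large complex structure limit. Since the structure sheaf of a simply connected Calabi--Yau threefold is always spherical, one expects the following statement about the rest of the moduli space.

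\begin{conjecture}[Folklore]\label{conifold}
Suppose that a smooth fiber $X_t$ of a maximally unipotent degeneration of simply connected Calabi--Yau threefolds contains a Lagrangian section $L$. Then $X_t$ admits a nodal degeneration with vanishing cycle $L$.
\end{conjecture}

As far as we know, singular members at finite distance have only been found in families for which one has equations, a Picard--Fuchs operator, or some other special geometry. Their existence is not automatic: there are simply connected Calabi--Yau threefolds with a large complex structure limit whose Weil--Petersson metric is complete (Example~\ref{borcea}). In this paper we show that the positive real locus forces such a member to exist.

\begin{theorem}\label{toricthm}
Let $\mathcal{X}\to\D$ be a real polarized toric degeneration of simply connected Calabi--Yau threefolds, with simple singularities and positive real gluing data. Then the Weil--Petersson metric on the moduli space of its smooth fibers is incomplete, and these fibers degenerate, as polarized varieties, to a singular Calabi--Yau threefold with canonical singularities.
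\end{theorem}

This is a special case of Theorem~\ref{mainthm}, which concerns any real degeneration having a section as a component of its real locus. We do not need the hypothesis on resolutions of the total space imposed in~\cite{BH}. Since the Gross--Siebert mirror is always defined over $\R$, we also obtain a statement with no reality assumption.

\begin{corollary}\label{mirrorcor}
The conclusions of Theorem~\ref{toricthm} hold for the Gross--Siebert mirror, formed with trivial gluing data, of any polarized toric degeneration of simply connected Calabi--Yau threefolds with simple singularities.
\end{corollary}

\begin{remark}
These results fall short of Conjecture~\ref{conifold}. We do not prove that the singularities are nodes, or that the section is a vanishing cycle. We also do not address the generation of the Fukaya category, which is left open in~\cite{BH}.
\end{remark}

Our main tool makes no reference to a degeneration. Let $X$ be a real polarized Calabi--Yau threefold, and let $d(X)\in(0,\infty]$ be its Weil--Petersson distance to the boundary of the moduli space. For a connected component $L$ of $X(\R)$, let $\ell^{p,q}$ denote the Hodge components of the Poincar\'e dual $\ell$ of $L$, and let $\|\cdot\|$ be the Hodge norm.

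\begin{theorem}\label{bogomolov}
Every connected component of the real locus satisfies
\[
\|\ell^{2,1}\|\leq\Big(\sqrt3+\frac{5}{d(X)}\Big)\|\ell^{3,0}\|\,.
\]
The constant $\sqrt3$ cannot be lowered.
\end{theorem}

Near a large complex structure limit, the inequality $\|\ell^{2,1}\|\leq\sqrt3\,\|\ell^{3,0}\|$ is mirror to Bogomolov's inequality, with the Mukai vector in place of the Chern character. The structure sheaf violates that inequality when $c_2$ is positive. We will show directly that a real section violates it too, and it follows that $d(X)$ is finite.

The next section states the general theorem and deduces it from five propositions, whose proofs occupy the rest of the paper.

\section{Constructing a singular limit}\label{mainsection}
A \textit{Calabi--Yau threefold} is a smooth connected complex projective threefold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. A \textit{real structure} on a polarized variety $(X,\mathcal{E})$ is an anti-holomorphic involution $\iota$ with $\iota^*\overline{\mathcal{E}}\cong\mathcal{E}$. A \textit{degeneration} is a smooth polarized family $\mathcal{X}^\circ\to\D^\circ$ over the punctured disk which extends to a projective family over $\D$. It is \textit{real} if it has a real structure covering complex conjugation.

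Let $M$ be a connected component of the coarse moduli space of polarized Calabi--Yau threefolds with a level $3$ structure on $H^3(X;\Z)/\mathrm{torsion}$. It is quasi-projective~\cite{Vie}. An automorphism preserving the polarization and the level structure has finite order and hence acts trivially on $H^3(X;\C)$. By the local Torelli theorem it acts trivially on the Kuranishi space. Thus $M$ is locally isomorphic to the Kuranishi space, and is smooth by the Bogomolov--Tian--Todorov theorem.

The variety $M$ carries a polarized variation of Hodge structure with unipotent local monodromies. We write $Q$ for its polarization, with sign chosen so that $\|a\|^2=i^{p-q}Q(a,\bar a)$ on $\mathcal{H}^{p,q}$. We write $\theta$ for the Higgs field and $\Omega$ for a local generator of the Hodge bundle $\lambda=\mathcal{H}^{3,0}$. Real tangent vectors are identified with their $(1,0)$-parts. The map $v\mapsto\theta_v\Omega$ is an isomorphism onto $\mathcal{H}^{2,1}$, and the \textit{Weil--Petersson metric} is
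\[
|v|\coloneqq\|\theta_v\Omega\|/\|\Omega\|\,.
\]
For $x\in M$, let $d(x)$ be the supremum of the radii $R$ for which the closed ball of radius $R$ about $x$ is compact. It does not depend on the level structure, and it is infinite exactly when $M$ is complete.

\begin{definition}
A \textit{singular limit} of $M$ is a singular projective threefold with canonical singularities and trivial canonical sheaf which is the special fiber of a flat family over a smooth curve. We require that the other fibers belong to $M$, and that their polarization extends to a relatively ample $\mathbb{Q}$-line bundle.
\end{definition}

We will detect singular limits with the following known criterion.

\begin{lemma}[\cite{Wang,Tos,Tak}]\label{criterion}
Let $(C,0)$ be a smooth pointed algebraic curve and let $C\setminus\{0\}\to M$ be a morphism which does not extend over $0$. If the logarithm $N$ of the monodromy annihilates the limiting Hodge line $F^3_{\lim}$, then $M$ is incomplete and has a singular limit.
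\end{lemma}
\begin{proof}
Wang~\cite{Wang} shows that $NF^3_{\lim}=0$ exactly when $0$ is at finite distance. In this case, after a finite base change, the family has a model with trivial relative canonical sheaf whose special fiber is irreducible with canonical singularities~\cite{Tos,Tak}. Take a small $\mathbb{Q}$-factorialization, and then the relative ample model of the polarization, which exists by~\cite{BCHM}. These modifications are crepant, so the special fiber remains canonical. If it were smooth, the morphism to $M$ would extend.
\end{proof}

The next definition is a real counterpart of the tropical Lagrangian sections of~\cite{BH}. A \textit{stratum} of a simple normal crossings divisor is a connected component of an intersection of its irreducible components.

\begin{definition}\label{realsection}
Let $\mathcal{X}^\circ\to\D^\circ$ be a real degeneration. A continuous family of connected components $L_t\subset X_t(\R)$, for small $t>0$, is a \textit{real section} if, after a base change $t\mapsto t^k$, there is a real projective snc model $\pi\colon\mathscr{X}\to\D$ in which the closure $P$ of $\bigcup_t L_t$ has the following properties.
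\begin{itemize}
\item[(i)] Near each point of $\partial P\coloneqq P\cap\mathscr{X}_0$ there are holomorphic coordinates defined over $\R$ in which $\pi=z_0\cdots z_j$ and $P=\{z\in\R^4\mid z_0,\ldots,z_j\geq0\}$.
\item[(ii)] The intersection of $P$ with each stratum of $\mathscr{X}_0$ is empty or contractible.
\end{itemize}
\end{definition}

The model need not be minimal, and its central fiber need not be reduced away from $P$.

\begin{theorem}\label{mainthm}
Let $\mathcal{X}^\circ\to\D^\circ$ be a real degeneration of Calabi--Yau threefolds with a real section $L_t$, and suppose that $X_t$ or $L_t$ has finite fundamental group. Then the moduli space $M$ of $X_t$ is incomplete and has a singular limit.
\end{theorem}

\subsection{The Yukawa coupling}
For a nonzero vector $v\in T_xM$, set
\[
\gamma(v)\coloneqq\frac{|Q(\theta_v^3\Omega,\Omega)|}{\|\Omega\|^2\,|v|^3}\,,\qquad\gamma(x)\coloneqq\max_{v}\gamma(v)\,.
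\]
This is the size of the Yukawa coupling. For the symmetric cube of a family of elliptic curves it is identically $2/\sqrt3$. The following two propositions say that a larger value can only be caused by a singularity at finite distance.

\begin{proposition}\label{localbound}
For every $x\in M$ we have $\gamma(x)\leq\frac{2}{\sqrt3}\big(1+\frac{1}{d(x)}\big)$.
\end{proposition}

\begin{proposition}\label{pole}
If $\gamma(x)>2/\sqrt3$ at some point of $M$, then there is a curve as in Lemma~\ref{criterion}, with $NF^3_{\lim}=0$, along which $\gamma$ tends to infinity.
\end{proposition}

\subsection{Following the real locus}
For a real class $\ell$ with $\ell^{3,0}\neq0$, put
\[
u(\ell)\coloneqq\|\ell^{2,1}\|/\|\ell^{3,0}\|\,.
\]
On a component $L$ of a real locus, $\Omega$ restricts to a constant multiple of a real volume form. Hence $L$ is orientable and its Poincar\'e dual satisfies $\ell^{3,0}\neq0$. This remains true under real deformations. On the other hand, if $u(\ell)$ is large compared with $\gamma$, then the gradient flow of $\|\ell^{3,0}\|$ reaches a zero after a finite distance. Comparing these two facts gives the following.

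\begin{proposition}\label{flow}
Let $\ell$ be dual to a component of $X(\R)$. Let $0<R<d(X)$ and $\eta\geq0$, and suppose that $\gamma\leq2/\sqrt3+\eta$ on the ball of radius $R$ about $X$. Then $u(\ell)\leq\sqrt3+\eta+1/R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{bogomolov}]
Write $d=d(X)$. If $d=\infty$, use Proposition~\ref{localbound} to take $\eta=0$, and let $R\to\infty$. Otherwise take $R=d/2$. On this ball $d(x)\geq d/2$, so we may take $\eta=4/(\sqrt3\,d)$, and $2+4/\sqrt3<5$. Sharpness is shown in Example~\ref{borcea}.
\end{proof}

\subsection{Sections near the large complex structure limit}
It remains to compute $u$ for a real section. The first correction to its limiting value is determined by intersection numbers.

\begin{proposition}\label{asymptotics}
Consider a degeneration with unipotent monodromy $e^N$, and a flat real class $\ell$ over the positive real axis with $N^3\ell\neq0$. At $t=e^{-2\pi y}$ we have
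\[
u(\ell)^2=3+24\,\frac{Q(\ell,N\ell)}{Q(\ell,N^3\ell)}\,y^{-2}+O(y^{-5/2})\,.
\]
\end{proposition}

\begin{proposition}\label{positivity}
In the setting of Theorem~\ref{mainthm}, make a base change so that the monodromy is unipotent, and let $\ell$ be dual to $L_t$. Then $Q(\ell,N\ell)$ and $Q(\ell,N^3\ell)$ are nonzero and have the same sign.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Propositions~\ref{asymptotics} and~\ref{positivity}, we have $u(\ell)>\sqrt3$ for all small $t>0$. Theorem~\ref{bogomolov} shows that $d(X_t)<\infty$, so $M$ is incomplete.

If $\gamma>2/\sqrt3$ somewhere, then Proposition~\ref{pole} and Lemma~\ref{criterion} give a singular limit. Suppose instead that $\gamma\leq2/\sqrt3$ on $M$. The outer components of $\theta_v$ have norm $|v|$, and its middle component is the contraction of the Yukawa coupling with $v$. So the period map $M\to\Gamma\backslash\mathcal{D}$ is Lipschitz for the Weil--Petersson metric and the complete invariant metric on the target. A path of finite length which leaves every compact subset of $M$ therefore has convergent image, and the period map is not proper.

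Choose a projective snc compactification of $M$. By Griffiths' properness theorem~\cite[\S9]{Gri}, the period map is proper if the monodromy about every boundary divisor has infinite order. Hence $N=0$ along some boundary divisor, and we apply Lemma~\ref{criterion} to a curve transverse to it.
\end{proof}

\subsection{Scope and relation to earlier work}
The hypothesis of a real section cannot be dropped.

\begin{example}\label{borcea}
Let $G=(\Z/2)^2$ act on a product $E_1\times E_2\times E_3$ of elliptic curves by even numbers of sign changes, and let $X$ be the $G$-Hilbert scheme. This is a simply connected Calabi--Yau threefold with $H^3(X;\mathbb{Q})=\bigotimes_j H^1(E_j;\mathbb{Q})$; see~\cite{Bor}. The resulting family over a product of three modular curves is smooth and projective. With a polarization of this family, the map $\mathbb{H}^3\to M$ is a local isometry from a complete manifold. So $M$ is complete.

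Taking $E_j=\C^*/t^{\Z}$ gives a real maximally unipotent degeneration. The integral of $\bigwedge_j d\log z_j$ over some component of $X_t(\R)$ grows like $|\log t|^3$, so this component has $N^3\ell\neq0$. By Proposition~\ref{asymptotics}, $u(\ell)\to\sqrt3$, although $d(X_t)=\infty$. This proves the last assertion of Theorem~\ref{bogomolov}.
\end{example}

Several ingredients of the argument have precedents. The flow used for Proposition~\ref{flow} is the attractor flow of Ferrara--Kallosh--Strominger~\cite{FKS}. Moore~\cite{Moo} proposed that a charge whose flow ends at a zero of the period, at a smooth point of the moduli space, supports no BPS state. Douglas--Reinbacher--Yau~\cite{DRY} used this principle to predict inequalities of Bogomolov type. For a general special Lagrangian the principle is obstructed by decay along the flow~\cite{Den}. Components of real loci cannot decay, and this is what makes a proof possible.

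Lu~\cite{Lu} used the maximum principle to bound the Yukawa coupling when the Weil--Petersson metric is complete. Proposition~\ref{localbound} is a local form of that bound with the sharp constant, which we need because Proposition~\ref{asymptotics} leaves no room. The sign in Proposition~\ref{positivity} agrees with the $\zeta(2)$-term computed for Batyrev hypersurfaces in~\cite{AGIS}. We derive it from a three-dimensional form of the conservation of charge for degenerations of K3 surfaces~\cite{FM}.

\subsection{Organization}
Part~1 is Hodge theory. We prove Propositions~\ref{localbound} and~\ref{pole} in \S\ref{maxsection}, Proposition~\ref{flow} in \S\ref{flowsection}, and Proposition~\ref{asymptotics} in \S\ref{limitsection}. Part~2 concerns real degenerations. We prove Proposition~\ref{positivity} in \S\ref{topsection}, and treat toric degenerations in \S\ref{toricsection}. The appendix proves an inequality for the essential skeleton which is used in \S\ref{topsection}.

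\part{Hodge theory}

\section{Maximum principles for the Yukawa coupling}\label{maxsection}
The Weil--Petersson metric is K\"ahler, with potential $-\log\|\Omega\|^2$. Thus on any immersed holomorphic curve, the Laplacian of the induced metric satisfies
\begin{equation}\label{potential}
\Delta\log\|\Omega\|^2=-4\,.
\end{equation}
In our normalization, Strominger's formula~\cite{Str,Wang2} for the bisectional curvature of unit vectors reads
\begin{equation}\label{strominger}
\Bis(v,w)=-2-2|\langle v,w\rangle|^2+2\,\frac{\|\theta_v\theta_w\Omega\|^2}{\|\Omega\|^2}\,.
\end{equation}
Here $\Bis(v,w)=\langle R(w,v)v,w\rangle+\langle R(Jw,v)v,Jw\rangle$, and the inner product in~\eqref{strominger} is the Hermitian one. In particular $\Bis\geq-4$.

\begin{lemma}\label{bochner}
If $\gamma(v)>0$, there is a holomorphic disk $c$ with $c'(0)=v$ such that
\[
\Delta\log\gamma(c')\geq6\gamma(v)^2-8\quad\text{at }0\,.
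\]
\end{lemma}
\begin{proof}
We may assume $|v|=1$. Take $c$ to be linear in K\"ahler normal coordinates, so that its Gauss curvature at $0$ is $\Bis(v,v)$. Since $|Q(\theta_v^3\Omega,\Omega)|=|Q(\theta_v^2\Omega,\theta_v\Omega)|$, we have $\gamma(v)\leq\|\theta_v^2\Omega\|/\|\Omega\|$. Hence $\Bis(v,v)\geq2\gamma(v)^2-4$. The function $Q(\theta_{c'}^3\Omega,\Omega)$ is holomorphic, and $-\Delta\log|c'|$ is the Gauss curvature. Using~\eqref{potential}, we find $\Delta\log\gamma(c')=4+3\Bis(v,v)$ at $0$.
\end{proof}

\subsection{The local estimate}
\begin{proof}[Proof of Proposition~\ref{localbound}]
Fix $x_0$ with $\gamma(x_0)>0$, and let $R<d(x_0)$. Let $r$ be the distance from $x_0$ and put $\psi=1-r^2/R^2$. Over the closed ball of radius $R$, the function $\psi\gamma$ attains a positive maximum at some unit vector $v\in T_xM$.

Since $r^2$ may not be smooth at $x$, we use a barrier. Let $\sigma\colon[0,1]\to M$ be a minimizing geodesic from $x_0$ to $x$, and extend each $\xi\in T_xM$ to a parallel field $\xi(s)$ along $\sigma$. With $r=r(x)$, set $\rho(s)=\sinh(\sqrt2rs)/\sinh(\sqrt2r)$, interpreted as $s$ if $r=0$. Let $E(\exp_x\xi)$ be the integral of the squared speed of the path $s\mapsto\exp_{\sigma(s)}(\rho(s)\xi(s))$. Then $E$ is smooth near $x$ and dominates the squared distance from $x_0$, with equality at $x$. The first and second variation formulas give $|\nabla E|\leq2r$ at $x$ and, along the disk of Lemma~\ref{bochner},
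\[
\Delta E\leq2\int_0^1\big(2\rho'^2+4r^2\rho^2\big)\,ds=4\sqrt2\,r\coth(\sqrt2r)\leq4+4\sqrt2R\,.
\]
On this disk, $\log\gamma(c')+\log(1-E/R^2)$ has a local maximum at $0$. Therefore
\[
6\gamma(v)^2-8\leq\frac{4+4\sqrt2R}{R^2\psi}+\frac{4}{R^2\psi^2}\,.
\]
Multiplying by $\psi^2\leq1$, we obtain
\[
6\gamma(x_0)^2\leq6\psi^2\gamma(v)^2\leq8+\frac{4\sqrt2}{R}+\frac{8}{R^2}\leq8\Big(1+\frac1R\Big)^2\,.
\]
Now let $R\to d(x_0)$.
\end{proof}

\subsection{Locating a pole}
Incompleteness provides a path of finite length, whereas Lemma~\ref{criterion} requires an algebraic curve. To find one we repeat the argument with algebraic barriers.

Let $\overline{M}$ be a smooth projective compactification with snc boundary $D=\sum D_i$, given locally by equations $z_i=0$. We use the following standard facts~\cite{Sch,CKS,Kol}. The Hodge bundles have canonical extensions to $\overline{M}$, compatible with blowups of the boundary, and $\theta$ has logarithmic poles. The Hodge metrics and any smooth metrics on these extensions bound one another up to a power of $\sum\big|\log|z_i|\big|$. The extension $\overline\lambda$ is nef, and its degree on a subvariety meeting $M$ is the integral of its Chern form, which is positive. Finally, on a curve transverse to $D$ with coordinate $z$, a generator of $\overline\lambda$ satisfies
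\begin{equation}\label{growth}
\|\Omega\|^2\asymp\big|\log|z|\big|^{j}\,,\qquad j=\max\{k\mid N^kF^3_{\lim}\neq0\}\,.
\end{equation}

\begin{lemma}\label{barriers}
After blowing up the boundary, there are integers $b_i>0$ such that, for all large $m$, the bundle $\overline\lambda^{m}(-\sum b_iD_i)$ is globally generated.
\end{lemma}
\begin{proof}
Let $A$ be very ample and set $A_0=K_{\overline M}\otimes A^{\dim M+1}$. By Kodaira vanishing and Castelnuovo--Mumford regularity, $A_0\otimes\overline\lambda^k$ is globally generated for every $k\geq0$. By Nakamaye's theorem~\cite[Theorem 10.3.5]{Laz}, the augmented base locus of $\overline\lambda$ is the union of the subvarieties on which it has degree zero, so it lies in $D$. Hence $\overline\lambda^{m_0}\otimes A_0^{-1}(-D)$ is generated over $M$ for some $m_0$. Its sections, regarded as sections of $\overline\lambda^{m_0}\otimes A_0^{-1}$, have a base ideal whose zero set is exactly $D$. Resolve this ideal to $\mathcal{O}(-\sum b_iD_i)$, and multiply by sections of $A_0\otimes\overline\lambda^{m-m_0}$.
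\end{proof}

\begin{proof}[Proof of Proposition~\ref{pole}]
Choose generators $s_k$ of $\overline\lambda^m(-\sum b_iD_i)$, and put $\Phi_m=\frac12\log\sum_k\|s_k\|^2$, using the Hodge metric on $\lambda^m$. Near $D$,
\begin{equation}\label{Phi}
\Phi_m=\sum_i b_i\log|z_i|+m\log\|\Omega\|+O(1)\,.
\end{equation}
In particular $\Phi_m$ is bounded above. By~\eqref{potential}, $\Delta\Phi_m\geq-2m$ on every holomorphic curve.

Under the isometry $TM\cong\mathcal{H}^{2,1}\otimes\lambda^{-1}$, the Yukawa coupling is a section of $\Sym^3(\mathcal{H}^{2,1})^\vee\otimes\lambda$. It is meromorphic along $D$, and its Hodge norm is comparable to $\gamma$. Let $a_i\geq0$ be the order of its pole along $D_i$, and put $\epsilon_0=\max_i a_i/b_i$, with $\epsilon_0=0$ if $D$ is empty.

For $\epsilon>\epsilon_0$, the function $\gamma e^{\epsilon\Phi_m}$ tends to zero along $D$. It therefore attains a maximum on the unit tangent bundle of $M$, and there Lemma~\ref{bochner} gives $6\gamma^2\leq8+2\epsilon m$. Thus
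\[
\gamma\,e^{\epsilon\Phi_m}\leq\sqrt{\frac{4+\epsilon m}{3}}\;e^{\epsilon\sup\Phi_m}\quad\text{on }M\,.
\]
By continuity this also holds for $\epsilon=\epsilon_0$. If $\epsilon_0=0$, it says that $\gamma\leq2/\sqrt3$ everywhere, contrary to the hypothesis. So $\epsilon_0=a_i/b_i>0$ for some $i$.

Take an algebraic curve transverse to $D_i$ at a general point. On it, $\gamma$ is bounded below by a positive multiple of $|z|^{-a_i}\big|\log|z|\big|^{-k}$, for some $k$ independent of $m$. By~\eqref{growth} and~\eqref{Phi}, the boundedness of $\gamma e^{\epsilon_0\Phi_m}$ implies $\epsilon_0mj/2\leq k$. Since $m$ is arbitrarily large, $j=0$.
\end{proof}

\section{The attractor flow of a real component}\label{flowsection}
Let $\widetilde{M}$ be the universal cover of $M$, and let $\ell$ be a flat real class on it. Where $\ell^{3,0}$ and $\ell^{2,1}$ are both nonzero, there is a unique unit vector field $v$ with
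\begin{equation}\label{attractor}
\theta_v\ell^{3,0}=u^{-1}\ell^{2,1}\,,\qquad u=u(\ell)\,.
\end{equation}

\begin{lemma}\label{riccati}
The field $v$ is the direction of steepest descent of $\|\ell^{3,0}\|$, and along its integral curves $u'\geq u^2-\gamma u-1$.
\end{lemma}
\begin{proof}
The Gauss--Manin connection is $\nabla^h+\theta+\theta^*$, where $\nabla^h$ is the unitary connection preserving the Hodge decomposition. Since $\ell$ is flat, for any tangent vector $w$ we have
\[
\nabla^h_w\ell^{3,0}=-\theta_w^*\ell^{2,1}\,,\qquad\nabla^h_w\ell^{2,1}=-\theta_w\ell^{3,0}-\theta_w^*\ell^{1,2}\,.
\]
The derivative of $\|\ell^{3,0}\|^2$ along $w$ is therefore $-2\operatorname{Re}\langle\ell^{2,1},\theta_w\ell^{3,0}\rangle$, which proves the first claim. Taking $w=v$ gives
\[
(\log\|\ell^{3,0}\|)'=-u\,,\qquad(\log\|\ell^{2,1}\|)'=-\frac1u-\frac{\operatorname{Re}\langle\ell^{1,2},\theta_v\ell^{2,1}\rangle}{\|\ell^{2,1}\|^2}\,.
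\]
Since $\ell$ is real, $\ell^{1,2}$ is the conjugate of $\ell^{2,1}$. By~\eqref{attractor},
\[
|\langle\ell^{1,2},\theta_v\ell^{2,1}\rangle|=u^2\,|Q(\theta_v^2\ell^{3,0},\theta_v\ell^{3,0})|=\gamma(v)\,\|\ell^{2,1}\|^2\,.
\]
Hence $(\log u)'\geq u-u^{-1}-\gamma$.
\end{proof}

Now suppose that $\ell$ is dual to a component $L$ of the fixed locus of a real structure $\iota$ on $X$. Let $x_0\in\widetilde{M}$ lie over $X$.

\begin{lemma}\label{persistence}
There is an isometric involution $\tau$ of $\widetilde M$ which fixes $x_0$ and preserves $\|\ell^{3,0}\|$. The class $\ell^{3,0}$ does not vanish on the component of its fixed locus through $x_0$.
\end{lemma}
\begin{proof}
Send a threefold $Y$ to its complex conjugate $\overline{Y}$, and compose its level structure with the matrix of $\iota^*$. This is an anti-holomorphic isometric involution of the moduli space. It fixes $X$, so it preserves $M$ and has a lift $\tau$ fixing $x_0$. It is covered by the map $\iota^*$ on flat classes, which exchanges $\mathcal{H}^{p,q}$ with $\mathcal{H}^{q,p}$ isometrically. As $\iota^*\ell=\pm\ell$, the function $\|\ell^{3,0}\|$ is invariant.

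At a fixed point $Y$, the isomorphisms $Y\to\overline{Y}$ respecting the polarizations and level structures form a torsor under the finite group of automorphisms preserving these data. Each extends uniquely to the Kuranishi family, covering $\tau$, and the automorphism groups are locally constant on $M$. So these isomorphisms form a finite covering space of the fixed locus. We can therefore continue $\iota$ along any path in the fixed locus starting at $x_0$, and it remains an involution by discreteness. The fixed sets of these involutions form a locally trivial family of compact manifolds. At the end of the path, $\ell$ is thus still dual to a component of a real locus, so $\ell^{3,0}\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flow}]
Put $w=u-\sqrt3-\eta$ and suppose that $w>1/R$ at $x_0$. Let $\sigma\colon[0,s_*)\to\widetilde M$ be the maximal integral curve of~\eqref{attractor} starting at $x_0$. The vector field is $\tau$-invariant, so $\sigma$ lies in the fixed locus of $\tau$. While $s\leq R$ and $w>0$, Lemma~\ref{riccati} gives
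\[
w'\geq(u-\sqrt3)\Big(u+\frac1{\sqrt3}\Big)-\eta u\geq uw\geq w^2\,.
\]
Hence $w$ increases and $s_*\leq1/w(0)<R$. Since $R<d(X)$, the curve $\sigma$ converges to a point $x_*\in\widetilde M$. By Lemma~\ref{persistence}, $\ell^{3,0}\neq0$ at $x_*$. Since $u\geq\sqrt3$ there, $\ell^{2,1}\neq0$ as well. So the vector field is defined near $x_*$, which contradicts the maximality of $s_*$.
\end{proof}

\section{Asymptotics of the Hodge components}\label{limitsection}
This section proves Proposition~\ref{asymptotics}. Let $(W,F_{\lim})$ be the limiting mixed Hodge structure on $H=H^3(X_t;\R)$. Since $N^3\neq0$ and $\dim F^3=1$, its only possible Hodge types are
\[
(3,3)\,,\quad(2,2)\,,\quad(2,1)\,,\ (1,2)\,,\quad(1,1)\,,\quad(0,0)\,,
\]
and the first and last occur once.

We use Deligne's splitting $F_{\lim}=e^{i\delta}\widetilde F$; see~\cite[\S\S2--3]{CKS}. Here $(W,\widetilde F)$ is split over $\R$ and polarized by $N$, and we write $H=\bigoplus H_k$ for its grading by weight. The operator $\delta=\sum_{j\geq2}\delta_j$ is real and infinitesimally symplectic. Each $\delta_j$ lowers the weight by $j$ and commutes with $N$, and $\delta_2$ has type $(-1,-1)$.

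Write $\ell=\sum\ell_k$ and $e=\ell_6\neq0$. Let $g_y$ act on $H_k$ by $y^{(k-3)/2}$. This is a real symplectic map which preserves $\widetilde F$. Put
\[
N_y=N+y^{-1}\delta_2\,,\qquad\varepsilon_y=\sum_{j\geq3}y^{-j/2}\delta_j\,,\qquad\ell_y=\sum_ky^{(k-6)/2}\ell_k\,.
\]
Then $g_ye^{iyN}F_{\lim}=\exp(iN_y+i\varepsilon_y)\widetilde F$, and $g_y\ell$ is a multiple of $\ell_y$.

Let $U(A,\ell')$ be the value of $u(\ell')^2$ for the Hodge structure $\exp(iA)\widetilde F$. This is a smooth function near $(N,e)$. By the nilpotent orbit theorem~\cite{Sch}, the quantity to be computed is $U(N_y+\varepsilon_y,\ell_y)$, up to an exponentially small error.

\begin{lemma}\label{remove}
We have $U(N_y+\varepsilon_y,\ell_y)=U(N_y,\ell_y)+O(y^{-5/2})$.
\end{lemma}
\begin{proof}
Both $N_y-N$ and $\ell_y-e$ are $O(y^{-1})$, and $\varepsilon_y=O(y^{-3/2})$. By Taylor's theorem it is enough to show that the derivatives of $U(\cdot,e)$ at $N$ in the directions $\delta_3$ and $\delta_4$ vanish.

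Let $S$ be the span of $e,Ne,N^2e,N^3e$, so that $H=S\oplus S^\perp$. The involution acting as $1$ on $S$ and $-1$ on $S^\perp$ preserves $Q$, $N$, $\widetilde F$ and $e$. Hence the derivative depends only on the diagonal blocks of $\delta_j$. The block on $S^\perp$ does not change the Hodge structure on $S$, and so does not change $U(\cdot,e)$. The block on $S$ is infinitesimally symplectic and commutes with $N$, so it is a combination of $N$ and $N^3$. These lower the weight by $2$ and $6$, so this block vanishes for $j=3,4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{asymptotics}]
The operator $A=N_y$ is real and of type $(-1,-1)$, and it polarizes $(W,\widetilde F)$ when $y$ is large. Put $\kappa=Q(e,A^3e)>0$. Decompose
\[
\ell_y=e+a_1Ae+\frac{a_2}{2}A^2e+\frac{a_3}{6}A^3e+\ell^\perp\,,
\]
where $\ell^\perp$ is $Q$-orthogonal to every $A^ke$. Then $a_k=O(y^{-k})$. Moreover $\ell^\perp=p+O(y^{-3/2})$, where $p\in H_4$ satisfies $A^2p=0$ and $p=O(y^{-1})$.

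In the Hodge structure $e^{iA}\widetilde F$, the span of the $A^ke$ is a Hodge substructure. Its parts of type $(3,0)$ and $(2,1)$ are spanned by $\Omega=e^{iA}e$ and $\Omega_1=A\Omega+\frac{3i}{2}\Omega$. Their squared norms are $\frac43\kappa$ and $\kappa$. Since
\[
Q(\ell_y,e^{zA}e)=\frac{\kappa}{6}\big(z^3-3a_1z^2+3a_2z-a_3\big)\,,
\]
pairing $\ell_y$ with $\Omega$ and $\Omega_1$ gives
\begin{align*}
\|\ell_y^{3,0}\|^2&=\frac{\kappa}{48}\Big((1-3a_2)^2+(3a_1-a_3)^2\Big)\,,\\
\|\ell_y^{2,1}\|^2&=\frac{\kappa}{16}\Big((1+a_2)^2+(a_1+a_3)^2\Big)+\|(\ell^\perp)^{2,1}\|^2\,.
\end{align*}
The $(2,1)$-part of $p$ is $\frac12(p+iAp)$, which has squared norm $\frac12Q(p,Ap)$. It follows that
\[
U(N_y,\ell_y)=3+24\Big(a_2-a_1^2+\frac{Q(p,Ap)}{\kappa}\Big)+O(y^{-5/2})\,.
\]
The expression in parentheses equals $Q(\ell_y,A\ell_y)/\kappa$. Finally,
\[
Q(\ell_y,A\ell_y)=y^{-2}Q(\ell,N\ell)+O(y^{-3})\,,\qquad\kappa=Q(\ell,N^3\ell)+O(y^{-1})\,.
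\]
Lemma~\ref{remove} completes the proof.
\end{proof}

\part{Real degenerations}

\section{Topology of real sections}\label{topsection}
Fix a model $\mathscr{X}$ as in Definition~\ref{realsection}, with central fiber $\bigcup D_i$. The nonempty intersections of $P$ with strata will be called \textit{faces}. The corresponding simplices form a subcomplex $B$ of the dual complex of $\mathscr{X}_0$.

Each face is a compact contractible manifold with corners, of dimension at most three, so its boundary is a sphere. Thus all links in $B$ are spheres and $B$ is a closed $3$-manifold. It is homotopy equivalent to $\partial P\cong L_t$. Let $B(\frac1d\Z)$ be the set of points whose barycentric coordinates lie in $\frac1d\Z$. If $f_j$ is the number of $j$-simplices, then $f_2=2f_3$ and $f_1=f_0+f_3$, so
\begin{equation}\label{ehrhart}
\#B(\tfrac1d\Z)=\sum_jf_j\binom{d-1}{j}=\frac{f_3}{6}\,d^3+\Big(f_0-\frac{f_3}{6}\Big)d\,.
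\end{equation}

The following lemma is the Euler characteristic version of the computation of $HF^*(L,\phi^d(L))$ in~\cite{BH}. We give a proof which does not use Floer theory.

\begin{lemma}\label{intersection}
Let $T$ be the monodromy on cohomology. Then $Q(\ell,T^d\ell)=\pm\#B(\frac1d\Z)$ for all $d\geq1$, with a sign independent of $d$.
\end{lemma}
\begin{proof}
Near $\partial P$, choose a compatible system of tubular neighborhoods of the $D_i$ in which $\pi$ is the product of the normal coordinates~\cite[\S5]{Cle}. We make all choices invariantly under the real structure. Let $r_i$, $R_i$ and $\Theta_i$ be the radius, the Euler field and the rotation field normal to $D_i$. These fields commute, and
\[
R_ir_j=\delta_{ij}r_j\,,\qquad\Theta_ir_j=0\,,\qquad R_i\pi=\pi\,,\qquad\Theta_i\pi=i\pi\,.
\]
Near each face, $P$ is a bundle of orthants over that face.

Fix a small $\epsilon>0$. Choose a smooth function $\chi$ which vanishes on $[\epsilon,\infty)$ and has negative derivative on $(0,\epsilon)$. For $t$ sufficiently small, the functions $\beta_i=\chi(r_i)/\sum_j\chi(r_j)$ define a map $\beta\colon L_t\to B$. The embeddings
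\[
\phi_\vartheta(p)=\exp\Big(\vartheta\sum_i\beta_i(p)\Theta_i\Big)(p)
\]
carry $L_t$ into $X_{te^{i\vartheta}}$. So it suffices to compute the intersection number of $L_t$ with $\phi_{2\pi d}(L_t)$. The point $\phi_{2\pi d}(p)$ lies in $P$ exactly when every $d\beta_i(p)$ is an integer, and then it equals $p$. The intersection is therefore the disjoint union of the sets $\beta^{-1}(b)$, for $b\in B(\frac1d\Z)$.

Near $\beta^{-1}(b)$ we may replace $\beta_i$ by $\beta_i-b_i$ in the formula for $\phi_{2\pi d}$. The local intersection number is then the index of the normal field $\sum(\beta_i-b_i)\Theta_i$ along $L_t$. In a logarithmic frame the $R_i$ are uniformly independent, and $\Theta_i-JR_i=O(\epsilon)$. So this field is homotopic, without changing its zero set, to $J\xi$, where
\[
\xi=\sum_i(\beta_i-b_i)R_i
\]
is tangent to $L_t$. Up to a sign depending only on the dimension, the contribution of $b$ is the index of $-\xi$.

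Let $V\subset L_t$ be the preimage of the open star of the simplex containing $b$ in its interior. The function $h=-\sum_{b_i>0}b_i\log\beta_i$ is proper on $V$, and is minimal exactly on $\beta^{-1}(b)$. We compute
\[
\xi h=\sum_{r_j<\epsilon}(\beta_j-b_j)^2\,\frac{r_j\chi'(r_j)}{\chi(r_j)}\,,
\]
which is negative away from $\beta^{-1}(b)$. By the Poincar\'e--Hopf theorem, the index of $-\xi$ is the Euler characteristic of $V$. The tubular projection makes $V$ a bundle of open simplices over the complement of a collar in the corresponding face. So $V$ is contractible, and every $b$ contributes the same sign.
\end{proof}

Let $X_K$ be the generic fiber over $K=\C(\!(t)\!)$, and let $\Sk(X_K)$ be its essential skeleton. Nicaise and Xu~\cite[Theorem 4.2.4]{NX} show that $\Sk(X_K)$ is a subcomplex and a deformation retract of the dual complex of $\mathscr{X}_0$. They also show that it is a pseudo-manifold, possibly with boundary. This means that it has pure dimension, is connected in codimension one, and has at most two top simplices along each face of codimension one.

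\begin{lemma}\label{skeleton}
We have $B=\Sk(X_K)$, and $\pi_1(B)$ is a quotient of $\pi_1(X_t)$.
\end{lemma}
\begin{proof}
In a complex of dimension three, homology classes of degree three are cycles. So every $3$-cycle modulo $2$ in the dual complex is supported on $\Sk(X_K)$, and in particular $B\subset\Sk(X_K)$. A pseudo-manifold cannot properly contain a closed manifold of its own dimension as a subcomplex, so equality holds.

The central fiber has a reduced component, so $\pi$ has a local section and $\pi_1(X_t)\to\pi_1(\mathscr{X})=\pi_1(\mathscr{X}_0)$ is onto. The last group surjects onto the fundamental group of the dual complex, which is $\pi_1(B)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{positivity}]
Under either hypothesis, $\pi_1(B)$ is finite. Lemma~\ref{charge} in the appendix then shows that $f_0-f_3/6>0$. If $T^k=e^N$ is unipotent, we have
\[
Q(\ell,T^{kd}\ell)=d\,Q(\ell,N\ell)+\frac{d^3}{6}\,Q(\ell,N^3\ell)\,.
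\]
Now compare coefficients, using Lemma~\ref{intersection} and~\eqref{ehrhart}.
\end{proof}

\section{Singular limits for toric degenerations}\label{toricsection}
We use complex analytic toric degenerations $\mathcal{X}\to\D$ as in~\cite{RS,Arg,BH}. The central fiber $X_0$ is a union of toric varieties glued along toric strata according to its gluing data. Its log structure is described by slab functions on the strata of codimension one, and the family is toroidal away from their zero locus $Z$. When the singularities are simple, the normalized slab functions are determined by the gluing data, and their coefficients are products of values of the gluing data~\cite[\S5]{GS1}.

A real toric degeneration has \textit{positive real gluing data} if its real structure is the standard one on each component, and the gluing data can be chosen with values in $\R_{>0}$. Its positive real locus was described by Arg\"uz~\cite{Arg} and Bai--Haney~\cite[\S7]{BH}.

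\begin{lemma}\label{toricsectionlemma}
A real projective toric degeneration of Calabi--Yau threefolds with simple singularities and positive real gluing data has a real section. This section is homotopy equivalent to the dual intersection complex.
\end{lemma}
\begin{proof}
Let $X_0^+$ be the union of the nonnegative parts of the components of $X_0$. In each affine toric chart, the slab functions have positive coefficients and a nonzero constant term. Hence $X_0^+$ is disjoint from $Z$.

Near $X_0^+$, the monomials in two standard charts for the log structure differ by gluing constants and powers of slab functions, which are positive on $X_0^+$. Lifting these monomials to real holomorphic functions, we obtain toric charts for $\mathcal{X}\to\D$ whose nonnegative parts agree on overlaps. For small $t>0$, the union of these parts meets $X_t$ in a compact open subset $L_t$ of $X_t(\R)$. This is the positive real locus.

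After a base change, the dual intersection complex has a projective unimodular triangulation~\cite{KKMS}. On the toroidal locus, this triangulation is induced by the normalized blowup of an ideal, defined by lower bounds for finitely many divisorial valuations. The same bounds define a real coherent ideal on the whole total space. Take its normalized blowup, and then a functorial log resolution which is an isomorphism over the snc locus. The result is a real projective snc model which agrees with the toric resolution over a neighborhood of $X_0^+$.

The closure $P$ of $\bigcup L_t$ is locally the nonnegative part of this toric resolution, which gives condition (i) of Definition~\ref{realsection}. Its faces correspond to the simplices $\sigma$ of the triangulation. If $\omega$ is the smallest cell of the dual intersection complex containing $\sigma$, then the interior of the face is a bundle over the positive part $\R_{>0}^{3-\dim\omega}$ of a torus orbit, with fiber $\R_{>0}^{\dim\omega-\dim\sigma}$. So every face is contractible. The complex $B$ is the chosen triangulation, and in particular $L_t$ is connected.
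\end{proof}

\begin{proof}[Proof of Theorem~\ref{toricthm}]
Apply Theorem~\ref{mainthm} to the real section of Lemma~\ref{toricsectionlemma}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mirrorcor}]
The fundamental group of a smooth fiber of the given degeneration surjects onto that of its central fiber, and hence onto that of its intersection complex. So this complex is a simply connected closed $3$-manifold. It is the dual intersection complex of the mirror.

With trivial gluing data, the mirror family of~\cite{GSreal} is projective. It has an analytic realization~\cite[Theorem 4.4]{RS}, which carries the standard real structure~\cite[\S7]{Arg}, \cite[\S7]{BH}. Its general fiber is smooth, since simple singularities in dimension three have smooth general fiber~\cite[Proposition 2.2]{GS2}. This fiber is a Calabi--Yau threefold in our sense, since the cohomology of the structure sheaf of the central fiber is that of the dual intersection complex~\cite[Proposition 2.37]{GS1}. Lemma~\ref{toricsectionlemma} gives a simply connected real section, and Theorem~\ref{mainthm} applies.
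\end{proof}

\part{Appendix}
\appendix
\section{Charges of the essential skeleton}
We keep the notation of \S\ref{topsection}.

\begin{lemma}\label{charge}
If $\pi_1(B)$ is finite, then the linear coefficient of~\eqref{ehrhart} is positive.
\end{lemma}
\begin{proof}
By Lemma~\ref{skeleton}, $B(\frac1d\Z)$ is the set of valuations in $\Sk(X_K)$ with values in $\frac1d\Z$. The essential skeleton after a base change of degree $k$ is the preimage of $\Sk(X_K)$~\cite[Lemma 4.1.9]{NX}. Since $\mathscr{X}$ is semistable along the strata of $B$, this preimage maps homeomorphically to $B$, and the effect on~\eqref{ehrhart} is to replace $d$ by $kd$. We may therefore make a base change and compute with a different model.

After a base change, $X_K$ has a projective $\mathbb{Q}$-factorial minimal dlt model with reduced central fiber $\bigcup D_i$ and trivial canonical divisor. Its dual complex is the essential skeleton~\cite{KNX}, and it is snc along every stratum of dimension one~\cite[\S4]{NXY}. From now on $B$ has the triangulation given by this model.

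An edge of $B$ corresponds to a normal surface $S$. Because $B$ is a closed manifold, the one-dimensional strata in $S$ form a cycle $\partial S$ of smooth rational curves. By adjunction, $K_S+\partial S\sim0$. The surface is smooth along $\partial S$ and has Du Val singularities elsewhere, so its minimal resolution is a Looijenga pair. We replace $S$ by this resolution. Its \textit{charge}
\[
q(S)=12-\sum_{C\subset\partial S}\big(3+(C^2)_S\big)
\]
is nonnegative, and vanishes exactly when $(S,\partial S)$ is toric~\cite[\S2]{Fri}.

A triangle of $B$ corresponds to a curve $C\subset D_1\cap D_2\cap D_3$, which meets the remaining components in two points. The central fiber is principal, so
\begin{equation}\label{triple}
\sum_{S\supset C}(C^2)_S=(D_1+D_2+D_3)\cdot C=-2\,.
\end{equation}
Summing over all edges gives
\[
\sum_Sq(S)=12f_1-7f_2=12\Big(f_0-\frac{f_3}{6}\Big)\,.
\]
It remains to exclude the possibility that every $S$ is toric.

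Suppose that this is the case. Let $C$ be a triangle with vertices $v_1,v_2,v_3$, and let $v$ and $v'$ be the opposite vertices of the two adjacent tetrahedra. Embed these tetrahedra in $\R^3$ so that
\[
v+v'=-\sum_{i=1}^3(D_i\cdot C)\,v_i\,.
\]
By~\eqref{triple} this relation is affine. It defines an affine structure on the complement of the $1$-skeleton of $B$.

We claim that the structure extends over the interior of each edge. Let $S\subset D_1\cap D_2$ have boundary curves $C_1,\ldots,C_n$. Consider a function on the star of the edge which is affine on each simplex, with values $a_1,a_2$ at the endpoints and $c_1,\ldots,c_n$ at the vertices of the link. It is affine across every triangle containing the edge if and only if
\[
a_1D_1|_S+a_2D_2|_S+\sum_jc_jC_j
\]
has degree zero on every $C_j$. Since $S$ is toric, the $C_j$ span $\Pic(S)$, which has rank $n-2$. So these functions form a space of dimension four. Each is determined by its restriction to one tetrahedron, so the monodromy about the edge is trivial. Those with $a_1=a_2=0$ come from characters of the torus, and they identify a transverse slice with the fan of $S$. This proves the claim.

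The universal cover $\widetilde B$ is a compact $3$-manifold, and it remains simply connected when its vertices are removed. The developing map therefore extends to a continuous map $\widetilde B\to\R^3$ which is open away from finitely many points. Its image is a compact subset of $\R^3$ with nonempty interior and finite boundary. No such set exists.
\end{proof}

\end{document}
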